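# The exact exponent of the linear programming bound in hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Cohn–Zhao linear programming bound for all continuous integrable auxiliary functions, as originally conjectured, and determine its asymptotic strength. In real, complex and quaternionic hyperbolic space of real dimension $n$, the optimal bound is $(e/2\pi)^{n/2+o(n)}$, uniformly in the radius of the balls. Hence packings in these spaces have density at most $2^{-(0.6044\ldots-o(1))n}$. We also show that in each fixed dimension the optimal density in real hyperbolic space is bounded below independently of the radius.

## 1. Introduction

Let $S=G/K$ be a symmetric space of noncompact type, where $G$ is the identity component of the isometry group, and let $o=eK$. Write $V_S(r)$, or $V(r)$, for the volume of a ball of radius $r$, and $v_n$ for the volume of the unit ball in $\mathbb R^n$.

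An *$r$-packing* is a set of points with pairwise distances at least $2r$. The *intensity* $\iota$ of a $G$-invariant random $r$-packing is its expected number of points per unit volume. The Bowen–Radin density $\Delta_S(r)$ is the supremum of $\iota V_S(r)$ over such packings [BR, W1].

Call $f:S\to\mathbb R$ *$r$-admissible* if it is $K$-invariant, continuous and integrable, and

* $f(x)\le0$ whenever $d(o,x)\ge 2r$;
* $\int f\varphi\ge0$ for every positive definite spherical function $\varphi$, and $\int f>0$.

Put
$$\mathrm{LP}_S(r)=V_S(r)\inf_{f\ r\text{-admissible}}\frac{f(o)}{\int f}.$$

The Cohn–Elkies bound [CE] on the Euclidean density $\Delta_{\mathbb R^k}$ is $\mathrm{LP}_{\mathbb R^k}=\inf v_kR^k g(0)/\widehat g(0)$. The infimum is over real Schwartz functions $g$ with $g(x)\le0$ for $|x|\ge2R$, $\widehat g\ge0$ and $\widehat g(0)>0$. It does not depend on $R$.

### Previous results

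Cohn and Zhao [CZ] conjectured that $\Delta_{\mathbb H^n}(r)\le \mathrm{LP}_{\mathbb H^n}(r)$ in real hyperbolic space $\mathbb H^n$. Building on work of Cohn, Lurie and Sarnak, they proved the bound for periodic packings. Wackenhuth [W1, W2] proved it for all invariant random packings of irreducible $S$ when $f$ is a Harish-Chandra $L^1$-Schwartz function, and treated other Gelfand pairs similarly. These results leave the size of the bound undetermined.

Cohn and Zhao also proved that $\Delta_{\mathbb H^n}(r)\le\sin^{n-1}(\vartheta/2)A(n,\vartheta)$ for $\pi/3\le\vartheta\le\pi$, where $A(n,\vartheta)$ is the largest size of a spherical code with angle $\vartheta$. With the Kabatiansky–Levenshtein bound this gives $2^{-(0.5990\ldots-o(1))n}$. The recent spherical code bounds of OpenAI [O, Chapter 2] and Salmon [S], inserted at $\vartheta=\pi/3$, improve the exponent to $0.60339\ldots$. I know of no earlier exponentially decaying bound for complex or quaternionic hyperbolic space.

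In Euclidean space, OpenAI [O, Chapter 1, Theorem 1.1] proved the conjecture of Afkhami-Jeddi, Cohn, Hartman, de Laat and Tajdini that
$$\lim_{k\to\infty}\mathrm{LP}_{\mathbb R^k}^{1/k}=\sqrt{e/2\pi}=2^{-0.6044005\ldots}.\tag{1}$$

### New results

**Theorem 1.** *For every symmetric space $S$ of noncompact type and every $r>0$, we have $\Delta_S(r)\le\mathrm{LP}_S(r)$.*

This removes the smoothness and rapid decay hypotheses from Wackenhuth's theorem and proves the Cohn–Zhao conjecture as stated.

**Theorem 2.** *For all $n\ge2$ and $r>0$,*
$$\Delta_{\mathbb H^n}(r)\le6\sqrt n\,\Delta_{\mathbb R^{n-1}},\qquad \mathrm{LP}_{\mathbb H^n}(r)\le6\sqrt n\,\mathrm{LP}_{\mathbb R^{n-1}}.$$

The main result covers every noncompact rank one symmetric space of large dimension.

**Theorem 3.** *Let $X$ be a real, complex or quaternionic hyperbolic space of real dimension $n$, and let $q=0,1,3$ respectively. There is an absolute constant $C$ such that for $n\ge C$ and all $r>0$,*
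$$\Big(\frac e{2\pi}\Big)^{n/2}e^{-Cn^{1/3}\log n}\le \mathrm{LP}_X(r)\le Cn^2\,\mathrm{LP}_{\mathbb R^{n+q-1}}.\tag{2}$$
*Consequently $\mathrm{LP}_X(r)^{1/n}\to\sqrt{e/2\pi}$ uniformly in $r\in(0,\infty)$, and*
$$\sup_{r>0}\Delta_X(r)\le 2^{-(0.6044005\ldots-o(1))n}.$$

So the density bound improves exponentially, and no choice of auxiliary functions or radii can improve the exponent further. The limit (1) is used only to deduce the last sentence of the theorem from (2).

The best general lower bound that I know is due to Gil Fernández, Kim, Liu and Pikhurko [FKLP]. For fixed large $n$ it has order $re^{-(n-1)r}$ as $r\to\infty$. This leaves room for an upper bound that decays with the radius. Our last result shows that in $\mathbb H^n$ there is none.

**Theorem 4.** *For every $n\ge2$, we have $\inf_{r>0}\Delta_{\mathbb H^n}(r)>0$.*

We do not determine the exponent of the true density, or that of $\mathrm{LP}_S$ in higher rank.

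## 2. Proof of Theorem 1

As in [W1], we use positivity of a covariance. The change is that we smooth the packing instead of approximating $f$.

Let $f$ be $r$-admissible, and let $P$ be an invariant random $r$-packing of intensity $\iota>0$. (Such packings exist, by thinning a Poisson process.) For $0<\varepsilon<r$ put
$$\Psi(x)=\#(P\cap B_\varepsilon(x))/V(\varepsilon).$$
Then $\Psi(x)\in\{0,1/V(\varepsilon)\}$ and $\mathbb E\Psi(x)=\iota$. Also
$$\mathbb E|\Psi(x)-\Psi(y)|^2\le\iota\operatorname{vol}(B_\varepsilon(x)\triangle B_\varepsilon(y))/V(\varepsilon)^2.$$
Hence $c(x)=\mathbb E[\Psi(o)\Psi(x)]-\iota^2$ is continuous, $K$-invariant and positive definite. By the Bochner–Godement theorem [Wo, Chapter 9], it is an integral of positive definite spherical functions against a finite positive measure. Therefore $\int fc\ge0$, that is,
$$\iota^2\int f\le\mathbb E\Big[\Psi(o)\int f\Psi\Big].$$

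Suppose $\Psi(o)\neq0$, and let $p$ be the point of $P$ in $B_\varepsilon(o)$. The integral $\int f\Psi$ is the sum, over $p'\in P$, of the averages of $f$ on $B_\varepsilon(p')$. The term for $p$ is at most $\sup_{B_{2\varepsilon}(o)}f$. Every other term is at most
$$\omega(\varepsilon)=\sup\{\max(f(x),0):d(o,x)\ge2r-2\varepsilon\},$$
and is nonpositive unless $d(o,p')<3r$. There are at most $V(4r)/V(r)$ such points $p'$. Thus
$$\iota\int f\le\sup_{B_{2\varepsilon}(o)}f+\frac{V(4r)}{V(r)}\,\omega(\varepsilon).$$
By continuity and the sign condition, $\omega(\varepsilon)\to0$ as $\varepsilon\to0$. So $\iota\int f\le f(o)$. ∎

## 3. Proof of Theorem 2

Put $k=n-1$. We use the upper half-space $\{(x,y):x\in\mathbb R^k,\ y>0\}$, with volume element $y^{-n}dx\,dy$ and distance given by
$$4\sinh^2(d/2)=\frac{|x-x'|^2+(y-y')^2}{yy'}.$$
Define $T>1$, $R$ and $m$ by
$$\frac{(T-1)^2}{T}=\frac{4\sinh^2r}{n},\qquad R=\sqrt{1-\tfrac1n}\,\sinh r,\qquad m=\int_1^T\frac{dy}{y^{n}}=\frac{1-T^{-k}}k.$$
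For two points of the slab $\Sigma=\{1<y<T\}$ we have $(y-y')^2/(yy')\le(T-1)^2/T$ and $yy'\ge1$. So within $\Sigma$,
$$d\big((x,y),(x',y')\big)\ge2r\ \Longrightarrow\ |x-x'|\ge2R.\tag{3}$$

We have $T^k-1\ge k(T-1)\ge\sqrt2\sinh r$ and $nv_n/v_k\le\sqrt{2\pi n}$. Moreover
$$V(r)=nv_n\int_0^r\sinh^kt\,dt\le\frac{nv_n}{k}\sinh^kr\,\tanh r.$$
Together these give
$$\frac{V(r)}{mv_kR^k}\le\sqrt{2\pi n}\,\sqrt e\,\Big(\tanh r+\frac1{\sqrt2\cosh r}\Big)\le\sqrt{3\pi en}<6\sqrt n.\tag{4}$$

**Densities.** Let $P$ be an invariant random $r$-packing of intensity $\iota$. By (3), the projection of $P\cap\Sigma$ to $\mathbb R^k$ is a stationary $R$-packing of intensity $\iota m$. Counting points in large cubes gives $\iota mv_kR^k\le\Delta_{\mathbb R^k}$. Now (4) proves the first inequality.

**Linear programs.** We turn this argument into an auxiliary function by averaging, in the manner of Rodemich and Cohn–Zhao [CZ, Theorem 3.4]. Let $g$ be a Cohn–Elkies function for radius $R$, and put $\tilde g(x,y)=g(x)\mathbf 1_{(1,T)}(y)$. Let $A_t$ denote averaging over hyperbolic spheres of radius $t$. Define a radial function of $t=d(o,\cdot)$ by
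$$f(t)=\int_1^T(A_t\tilde g)(0,y)\,\frac{dy}{y^n}.$$

Spheres centred in $\Sigma$ meet $\partial\Sigma$ in null sets, so $f$ is continuous by dominated convergence. We have $f(0)=mg(0)$, and (3) gives $f(t)\le0$ for $t\ge2r$.

Polar coordinates about $(0,y)$ show that $\|f\|_1\le m^2\|g\|_1$. They also show that, for bounded continuous radial $\varphi$,
$$\int_{\mathbb H^n}f\varphi=\int_{\mathbb R^k}g\,\Theta,\qquad\Theta(x)=\int_1^T\!\!\int_1^T\varphi\big(d((0,y),(x,y'))\big)\frac{dy\,dy'}{(yy')^n}.$$
In particular, $\int f=m^2\widehat g(0)>0$.

Suppose $\varphi$ is positive definite. Testing its kernel against the measures $\sum_jc_j\delta_{x_j}\otimes \mathbf 1_{(1,T)}y^{-n}dy$ shows that $\Theta$ is positive definite on $\mathbb R^k$. Bochner's theorem and $\widehat g\ge0$ then give $\int g\Theta\ge0$.

So $f$ is $r$-admissible, with $f(0)/\int f=g(0)/(m\widehat g(0))$. The second inequality follows from (4). ∎

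## 4. Harmonic analysis in rank one

In Sections 4–6, $C$ denotes absolute constants, which may change from line to line, and $n$ exceeds an absolute constant. Scale $X$ so that its maximal sectional curvature is $-1$, and put
$$a=n/2,\qquad b=(q+1)/2,\qquad\rho=a+b-1.$$

We recall standard facts from [Ko, FK]. In the radial variable $x=\sinh^2t$, the volume element and the spherical functions are
$$d\mathrm{vol}=\frac{\pi^a}{\Gamma(a)}x^{a-1}(1+x)^{b-1}dx,\qquad\varphi_\lambda={}_2F_1\Big(\frac{\rho+i\lambda}2,\frac{\rho-i\lambda}2;a;-x\Big).$$
We have $\varphi_{i\rho}=1$, and $|\varphi_\lambda|\le1$ for $\lambda\in\mathcal D_\rho:=\mathbb R\cup i[-\rho,\rho]$. The set of $\lambda$ for which $\varphi_\lambda$ is positive definite contains $\mathbb R$ and is contained in $\mathcal D_\rho$. It equals $\mathcal D_\rho$ when $q=0$. For real $\lambda$,
$$|\varphi_\lambda|\le\varphi_0=O_n\big((1+t)e^{-\rho t}\big).\tag{5}$$

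Write $\widehat f(\lambda)=\int f\varphi_\lambda\,d\mathrm{vol}$. The Plancherel measure on $(0,\infty)$ is
$$d\nu=\frac1{4\pi^{a+1}\Gamma(a)}\left|\frac{\Gamma(\frac{\rho+i\lambda}2)\,\Gamma(\frac{a-b+1+i\lambda}2)}{\Gamma(i\lambda)}\right|^2d\lambda.\tag{6}$$
If $f$ is radial, continuous and integrable, and $\widehat f\ge0$ on $\mathbb R$, then
$$f=\int_0^\infty\widehat f(\lambda)\varphi_\lambda\,d\nu,\qquad |f|\le f(0)=\int_0^\infty\widehat f\,d\nu.\tag{7}$$
Indeed, apply inversion to $f*\chi*\chi$, where $\chi$ runs through a smooth radial approximate identity. Fatou's lemma at the origin gives $\widehat f\in L^1(\nu)$, and dominated convergence gives (7).

Finally, comparing derivatives in $r$ gives
$$\frac12\le\frac{V_X(r)}{v_n\sinh^nr\,\cosh^{q-1}r}\le2.\tag{8}$$

## 5. An uncertainty principle uniform in the radius

**Proposition 5.** *Let $f$ be a radial, continuous, integrable function on $\mathbb H^n$ with $\widehat f\ge0$ on $\mathbb R$. If $\int_{B_{2r}(o)}|f|\ge\frac12\|f\|_1$, then*
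$$\|f\|_1\le(2\pi/e)^{n/2}\,e^{Cn^{1/3}\log n}\,V(r)f(0).$$

The strategy of bounding interior mass through a Mellin transform and harmonic measure on a strip comes from [O, Chapter 1]; see also [S]. Two further ingredients are needed here. First, in the variable $\sinh^2(t/2)$, the Mellin transform of a spherical function is the Euclidean gamma factor times a factor that does not depend on the dimension. Second, uniformity in $r$ requires control of that factor arbitrarily close to its poles. We begin with this control.

**Lemma 6.** *Let $\sigma$ be a probability measure on $(0,\infty)$, and put*
$$\kappa_\lambda(\zeta)=\frac{\Gamma(\zeta+i\lambda)\Gamma(\zeta-i\lambda)}{|\Gamma(\frac12+i\lambda)|^2},\qquad J(\zeta)=\int\kappa_\lambda(\zeta)\,d\sigma(\lambda).$$
*Then $\int_I\log^+|J(\xi+iv)|\,dv\le C$ for every $0<\xi<\frac12$ and every interval $I$ of length one.*

*Proof.* Since $|\Gamma(\frac12+iv)|^2=\pi/\cosh\pi v$,
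$$|\kappa_\lambda(\tfrac12+iv)|^2=\frac{\cosh^2\pi\lambda}{\cosh^2\pi\lambda+\sinh^2\pi v}\le1.$$
The relation $\kappa_\lambda(\zeta)=\kappa_\lambda(\zeta+1)/(\zeta^2+\lambda^2)$ then gives $|\kappa_\lambda|\le4$ on $\operatorname{Re}\zeta=-\frac12$.

In the strip $|\operatorname{Re}\zeta|\le\frac12$ we have $|\zeta/(\zeta+1)|\le1$. The only poles of $\frac\zeta{\zeta+1}\kappa_\lambda(\zeta)$ there are simple poles at $\pm i\lambda$. Their residues $c_\lambda,\overline{c_\lambda}$ satisfy
$$|c_\lambda|^2=\frac{\lambda\coth\pi\lambda}{4\pi(1+\lambda^2)}\le1.$$
The function
$$\frac\zeta{\zeta+1}\kappa_\lambda(\zeta)-\frac{c_\lambda}{\zeta-i\lambda}-\frac{\overline{c_\lambda}}{\zeta+i\lambda}$$
is holomorphic in the strip, tends to zero at infinity, and has modulus at most $8$ on the boundary. So its modulus is at most $8$ throughout.

Integrate in $\lambda$, and split the residues into the positive and negative parts of their real and imaginary parts. For $0<\operatorname{Re}\zeta<\frac12$ we obtain
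$$\Big|\frac\zeta{\zeta+1}J(\zeta)\Big|\le8+\sum_{j=1}^4|H_j(\zeta)|,\qquad H_j(\zeta)=\int_{\mathbb R}\frac{d\sigma_j(\lambda)}{\zeta-i\lambda},$$
where each $\sigma_j$ is a positive measure of mass at most $2$.

We finish with the classical Kolmogorov–Smirnov argument. Since $\operatorname{Re}H_j\ge0$, the function $\operatorname{Re}\sqrt{H_j}$ is at least $|H_j|^{1/2}/\sqrt2$. It is bounded and harmonic on $\operatorname{Re}\zeta\ge\xi$. Poisson's formula gives, for every real $v_0$,
$$\frac1\pi\int\frac{|H_j(\xi+iv)|^{1/2}}{1+(v-v_0)^2}\,dv\le\sqrt2\,|H_j(\xi+1+iv_0)|^{1/2}\le2.$$
The lemma follows because $\log^+|J|\le\log(1+1/|v|)+\sqrt8+\sum_j|H_j|^{1/2}$ at $\xi+iv$. ∎

**Lemma 7.** *Let $h(y)=-\frac12\log(1+y^2)-|y|\arctan(1/|y|)$ and $p_0(y)=\frac{\pi}{2(\cosh\pi y+1)}$. Then $h$ decreases in $|y|$, and $\int_{\mathbb R} hp_0=\log\frac{\pi}{2e}$.*

*Proof.* We have $h(0)=0$. For $y>0$ we have $h'(y)=-\arctan(1/y)$ and $\int_{|t|>y}p_0=2/(e^{\pi y}+1)$. Hence
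$$\int hp_0=-\log2+2\int_0^\infty\frac{\arctan y}{e^{\pi y}+1}\,dy.$$
Binet's second formula states that
$$\beta(z):=\log\Gamma(z)-(z-\tfrac12)\log z+z-\tfrac12\log2\pi=2z\int_0^\infty\frac{\arctan y}{e^{2\pi zy}-1}\,dy.$$
Since $\frac1{e^{\pi y}+1}=\frac1{e^{\pi y}-1}-\frac2{e^{2\pi y}-1}$, the integral we need equals $\beta(\frac12)-\beta(1)=\frac12\log(\pi/e)$. ∎

*Proof of Proposition 5.* By (7) we may assume $f(0)=1$, so that $\sigma=\widehat f\nu$ is a probability measure. Put $M=\|f\|_1$, $u=\sinh^2(t/2)$ and $U=\sinh^2r$. Then $B_{2r}(o)=\{u<U\}$, and
$$d\mathrm{vol}=\frac{(4\pi)^a}{\Gamma(a)}u^{a-1}(1+u)^{a-1}du.$$
Choose $\eta\in(0,\frac12)$ such that
$$U^{-\eta}\le2(1+U)^{-1/2}.\tag{9}$$
For this, take $\eta$ near $0$ if $U\le1$, and near $\frac12$ if $U>1$. All constants below are independent of $\eta$. Put $L=a-\eta$.

**Step 1: the Mellin transform.** The function
$$Z(s)=\int f\cdot(u/U)^{-s}\,d\mathrm{vol}$$
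is bounded and continuous on $0\le\operatorname{Re}s\le L$, and holomorphic in the interior. On the imaginary axis, $|Z|\le M$.

The quadratic and Euler transformations of ${}_2F_1$ give
$$\varphi_\lambda={}_2F_1(\rho+i\lambda,\rho-i\lambda;a;-u)=(1+u)^{1-a}\,{}_2F_1(\tfrac12+i\lambda,\tfrac12-i\lambda;a;-u).$$
For $0<\operatorname{Re}w<\frac12$, formula 15.14.1 of [D] reads
$$\int_0^\infty u^{w-1}\,{}_2F_1(\tfrac12+i\lambda,\tfrac12-i\lambda;a;-u)\,du=\frac{\Gamma(a)\Gamma(w)}{\Gamma(a-w)}\,\kappa_\lambda(\tfrac12-w).$$
Inserting (7) and taking $w=a-s$, we obtain
$$Z(s)=(4\pi)^aU^s\,\frac{\Gamma(a-s)}{\Gamma(s)}\,J(\tfrac12-a+s)\qquad(\operatorname{Re}s=L).\tag{10}$$
Fubini's theorem applies by (5): uniformly in $\lambda$, the integrand is $O(u^{\eta-1})$ at zero and $O(u^{\eta-3/2}\log u)$ at infinity.

**Step 2: the right boundary.** For $\operatorname{Re}z>0$, Stirling's formula gives
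$$\log|\Gamma(z)|=\operatorname{Re}(z\log z-z)+O\big(1+\big|\log|z|\big|\big).$$
Thus, up to errors $O(\log n+|\log|y||)$,

* $\log|\Gamma(\eta-iLy)|$ equals $-\pi L|y|/2$;
* $\log|\Gamma(L+iLy)|$ equals $\log\Gamma(a+1)+L\big(\frac12\log(1+y^2)-y\arctan y\big)$.

By (8) and (9), $(4\pi)^aU^L/\Gamma(a+1)\le4\cdot2^nV(r)$. So (10) gives
$$\log|Z(L+iLy)|\le\log(2^nV(r))+Lh(y)+E(y),\tag{11}$$
where
$$E(y)=C\log n+C\big|\log|y|\big|+\log^+|J(\tfrac12-\eta+iLy)|.$$
Applying Lemma 6 to $\lceil L\rceil$ consecutive unit intervals and rescaling, we get
$$\int_j^{j+1}E(y)\,dy\le C\log(n+|j|)\qquad(j\in\mathbb Z).\tag{12}$$

**Step 3: an interior line.** Put $\theta=n^{-1/3}$ and
$$p_\theta(y)=\frac{\sin\pi\theta}{2\theta(\cosh\pi y+\cos\pi\theta)}.$$
This is a probability density. In the strip $0<\operatorname{Re}z<1$, harmonic measure from the point $\theta$ has density $\theta p_\theta$ on the right boundary. Uniformly in $y$,
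$$p_\theta(y)=(1+O(\theta^2))\,p_0(y)\le Ce^{-\pi|y|}.$$

Let $h_\theta=p_\theta*h$. The function $\log|Z|$ is subharmonic and bounded above, so it is at most the Poisson integral of its boundary values. With (11) and (12), this gives
$$\log|Z(L(\theta+iv))|\le(1-\theta)\log M+\theta\Big[\log(2^nV(r))+Lh_\theta(v)+C\log n+C\log(1+|v|)\Big].\tag{13}$$

We use three properties of $h_\theta$.

* By Lemma 7, $h_\theta(0)=\log\frac\pi{2e}+O(\theta^2)$.
* Both $h$ and $p_\theta$ are even and decrease in $|y|$, so $h_\theta(v)\le h_\theta(0)$.
* Since $h(y)\le C-\log(1+|y|)$ and $p_\theta$ decays exponentially, $h_\theta(v)\le C-\log(1+|v|)$.

For large $n$ we have $\theta L\ge3$, and therefore
$$\theta Lh_\theta(v)\le(\theta L-3)h_\theta(0)+3h_\theta(v)\le\theta Lh_\theta(0)+C-3\log(1+|v|).$$
The coefficient $C\theta$ of $\log(1+|v|)$ in (13) is at most $1$ for large $n$. Hence
$$|Z(L(\theta+iv))|\le\frac{CM^{1-\theta}N^\theta}{(1+|v|)^2},\tag{14}$$
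where
$$N=n^C2^nV(r)e^{Lh_\theta(0)}\le(2\pi/e)^{n/2}e^{Cn^{1/3}}V(r).$$

**Step 4: inversion.** In the variable $\tau=\log(u/U)$, write $f\,d\mathrm{vol}=\phi(\tau)\,d\tau$. Then $Z(s)=\int\phi(\tau)e^{-s\tau}d\tau$. Fourier inversion on the line $\operatorname{Re}s=\theta L$, together with (14), gives
$$|\phi(\tau)|\le CLe^{\theta L\tau}M^{1-\theta}N^\theta.$$
By hypothesis,
$$\frac M2\le\int_{-\infty}^0|\phi(\tau)|\,d\tau\le\frac C\theta M^{1-\theta}N^\theta.$$
So $M\le(2C/\theta)^{1/\theta}N$, which is the claimed bound. ∎

## 6. Proof of Theorem 3

If $q=0$, the upper bound in (2) follows from Theorem 2. An $r$-admissible $f$ has positive integral and is nonpositive outside $B_{2r}(o)$. So more than half of its absolute mass lies in that ball, and Proposition 5 gives the lower bound.

Now let $q\in\{1,3\}$ and $\mu=q/2$. We compare $X$ with two real hyperbolic spaces:

* $X_1=\mathbb H^{n+q}$, whose parameters $(a,b,\rho)$ are $(a+\mu,\frac12,\rho)$;
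* $X_2=\mathbb H^{n-q}$, whose parameters are $(a-\mu,\frac12,\rho-q)$.

Radial functions are written in the variable $x=\sinh^2t$. We use the Weyl fractional integral, a classical tool for Jacobi functions [Ko]:
$$Wg(x)=\frac{\pi^\mu}{\Gamma(\mu)}\int_x^\infty g(y)(y-x)^{\mu-1}dy.$$

If $g$ is continuous and $\int_1^\infty|g(y)|y^{\mu-1}dy<\infty$, then $Wg$ is continuous on $[0,\infty)$. This condition holds in both applications below. If moreover $g\le0$ on $[\sinh^22r,\infty)$, then the same is true of $Wg$, and
$$Wg(0)\le v_q\sinh^q(2r)\sup|g|.\tag{15}$$

Put $D_c(x)=\pi^cx^{c-1}/\Gamma(c)$. Bateman's integral states that
$$\frac{\pi^\mu}{\Gamma(\mu)}\int_0^y{}_2F_1(A,B;c;-x)D_c(x)(y-x)^{\mu-1}dx={}_2F_1(A,B;c+\mu;-y)D_{c+\mu}(y).$$
(It follows from termwise beta integrals for $y<1$ and analytic continuation.) Whenever Fubini's theorem applies, we therefore have
$$\int_0^\infty Wg(x)\,{}_2F_1(A,B;c;-x)D_c(x)\,dx=\int_0^\infty g(y)\,{}_2F_1(A,B;c+\mu;-y)D_{c+\mu}(y)\,dy.\tag{16}$$

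The Plancherel measures $\nu_1,\nu,\nu_2$ of $X_1,X,X_2$ satisfy
$$\nu\le C\nu_1,\qquad\nu_2\le C\nu.\tag{17}$$
Indeed, by (6), each of $d\nu/d\nu_1$ and $d\nu_2/d\nu$ is at most $Cn^\mu|\Gamma(z)/\Gamma(z+\mu)|^2$ for some $z$ with $\operatorname{Re}z\ge n/4-1$. The beta integral gives
$$\left|\frac{\Gamma(z)}{\Gamma(z+\mu)}\right|\le\frac{\Gamma(\operatorname{Re}z)}{\Gamma(\operatorname{Re}z+\mu)}\le Cn^{-\mu}.$$

**Upper bound.** Let $f_1$ be $r$-admissible on $X_1$. Define a function on $X$ by
$$f=(1+x)^{1-b}\,W\big[(1+y)^{-1/2}f_1\big].$$
Apply (16) with $c=a$ and $A,B=(\rho\pm i\lambda)/2$. Taking $\lambda=i\rho$ and $|f_1|$ in place of $f_1$ shows that $f$ is integrable and justifies Fubini's theorem. We obtain $\widehat f=\widehat{f_1}$ on $\mathcal D_\rho$.

Since $X_1$ is real hyperbolic, $\widehat{f_1}\ge0$ on all of $\mathcal D_\rho$. So $f$ is $r$-admissible, and $\int f=\int f_1$.

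By (7), (15) and (17),
$$f(0)\le C\min(1,\sinh^q2r)\,f_1(0)\le C\tanh^q(r)\,f_1(0).$$
By (8), $\tanh^q(r)V_X(r)\le Cn^{q/2}V_{X_1}(r)$. Hence $\mathrm{LP}_X(r)\le Cn^{q/2}\mathrm{LP}_{X_1}(r)$. Theorem 2 now gives the upper bound in (2).

**Lower bound.** Let $f$ be $r$-admissible on $X$, and put $f_2=Wf$ on $X_2$.

Let $\psi$ be the spherical function of $X_2$ with parameter $i\rho$. It is the average of $(\cosh t+\omega_1\sinh t)^q$ over unit vectors $\omega\in\mathbb R^{n-q}$. Thus
$$\psi=\cosh t\quad(q=1),\qquad\psi=\cosh^3t+\frac{3\cosh t\sinh^2t}{n-3}\quad(q=3).$$
In both cases $\psi$ is increasing and $1\le\psi\le e^{qt}$.

Euler's transformation gives
$$(1+x)^{b-1}\varphi_\lambda={}_2F_1(A,B;a;-x),\qquad A,B=\frac{a-b+1\pm i\lambda}2.$$
The numbers $A,B$ are the same for $X$ and $X_2$, so we may apply (16) with $c=a-\mu$. Taking $\lambda=i\rho$ and $|f|$ in place of $f$ shows that $\int|f_2|\psi\le\|f\|_1$. In particular $f_2$ is integrable, and Fubini's theorem applies for real $\lambda$ as well. We obtain
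$$\widehat{f_2}=\widehat f\ge0\ \text{ on }\mathbb R,\qquad\int_{X_2}f_2\psi=\int_Xf>0.$$

Let $\psi_*\le e^{2qr}$ be the value of $\psi$ at $t=2r$. Since $\psi$ increases and $f_2\le0$ for $t\ge2r$,
$$0<\int_Xf\le\psi_*\Big(\int_{t<2r}|f_2|-\int_{t\ge2r}|f_2|\Big)\le e^{2qr}\|f_2\|_1.$$
So Proposition 5 applies to $f_2$.

As before, (7), (15) and (17) give $f_2(0)\le C\tanh^q(r)f(0)$. By (8) and $e^r\le2\cosh r$,
$$e^{2qr}\tanh^q(r)\,V_{X_2}(r)\le Cn^{q/2}V_X(r).$$
Combining these estimates,
$$\int_Xf\le(2\pi/e)^{n/2}e^{Cn^{1/3}\log n}\,V_X(r)f(0).$$
This is the lower bound in (2). The remaining assertions follow from (1) and Theorem 1. ∎

The lower bound used $\widehat f(\lambda)\ge0$ only for real $\lambda$. So the exponent would not improve even if the positivity conditions on the complementary series were dropped.

## 7. Proof of Theorem 4

Here constants may depend on $n$, but not on $r$. For $r\le1$, the covering bound $\Delta_{\mathbb H^n}(r)\ge V(r)/V(2r)$ suffices (see [FKLP]). Let $r\ge1$.

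Haglund and Wise proved that uniform arithmetic hyperbolic lattices of simple type are virtually fundamental groups of compact special cube complexes [HW2]. Together with [HW1], this gives the following statement.

> For each $n\ge2$ there is a torsion-free cocompact lattice $\Lambda<\mathrm{SO}_0(n,1)$ that embeds in a finitely generated right-angled Artin group $A$ and acts cocompactly on a convex subcomplex $Y$ of the universal cover of the Salvetti complex of $A$.

We apply their canonical completion to the cubical hull of a ball. The hull estimate is a version of one by Haglund [H]. Canonical completion was used quantitatively, for residual finiteness, in [BHP].

The vertices of $Y$ are elements of $A$, and after conjugating we may assume $1\in Y$. Choose a $\Lambda$-equivariant map $\Pi$ from these vertices to the orbit $\Lambda o$, with $\Pi(1)=o$. It has fibres of bounded size and is a quasi-isometry to $\mathbb H^n$. Let $D$ be the diameter of $\Lambda\backslash\mathbb H^n$, and put
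$$Q=\{\gamma\in\Lambda:d(o,\gamma o)\le r+D\}.$$
Let $\Omega\supseteq Q$ be the set of vertices of $Y$ that lie in every halfspace containing $Q$. It is convex in the Cayley graph of $A$.

**Step 1: $|\Omega|=O(V(r))$.** Let $z\in\Omega$. Consider the hyperplanes dual to the edges of $Y$ at $z$; their number $k$ is bounded. For the $j$th hyperplane, choose $\gamma_j\in Q$ on the same side as $z$.

Put $z_1=\gamma_1$, and let $z_j$ be the median of $z_{j-1},\gamma_j,z$. A median lies in every halfspace that contains two of the three vertices. By induction, $z_j$ is on the same side as $z$ of the first $j$ hyperplanes. Hence $z_k=z$.

Each $z_j$ lies on a combinatorial geodesic from $z_{j-1}$ to $\gamma_j$. By the Morse lemma and the convexity of hyperbolic balls,
$$d(o,\Pi z_j)\le\max\{d(o,\Pi z_{j-1}),\,r+D\}+O(1).$$
So $d(o,\Pi z)\le r+O(1)$. Counting orbit points gives $|\Omega|=O(V(r))$.

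**Step 2: a subgroup of index $|\Omega|$.** For a standard generator $s$ of $A$, convexity shows that $\Omega$ meets each line $z\langle s\rangle$ in an interval. Let $s$ act on each such interval by right multiplication, except that it sends the last point to the first.

If distinct generators $s,s'$ commute, convexity shows that $\Omega$ meets each plane $z\langle s,s'\rangle$ in a rectangle. The two permutations shift different coordinates of this rectangle cyclically, so they commute. We thus obtain a right action of $A$ on $\Omega$.

Following a geodesic inside $\Omega$ shows that $1\cdot z=z$ for every $z\in\Omega$. Therefore the stabilizer $A'$ of $1$ has index $|\Omega|$, and the cosets $A'z$ for $z\in\Omega$ are distinct.

**Step 3: the packing.** Put $\Lambda'=\Lambda\cap A'$, so that $[\Lambda:\Lambda']\le|\Omega|$. Suppose $\gamma'\in\Lambda'$ and $d(o,\gamma'o)<2r$. Choose $\gamma\in\Lambda$ with $\gamma o$ within distance $D$ of the midpoint of $o$ and $\gamma'o$. Then $\gamma$ and $\gamma'^{-1}\gamma$ both lie in $Q$ and in the coset $A'\gamma$. By Step 2, $\gamma'=1$.

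Hence $\Lambda'o$ is an $r$-packing. Its translate by a Haar-random element of $\mathrm{SO}_0(n,1)/\Lambda'$ is an invariant random packing, with density
$$\frac{V(r)}{[\Lambda:\Lambda']\operatorname{vol}(\Lambda\backslash\mathbb H^n)}.$$
By Step 1, this is bounded below independently of $r$. ∎
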